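\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\n}{\mathbf n}
\newcommand{\m}{\mathbf m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bP}{\mathbf P}
\newcommand{\bK}{\mathbf K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\ext}{\partial^{\mathrm{ext}}}
\newcommand{\bs}{\beta_{\mathrm{slab}}}

\title{Exponential decay of truncated correlations\\ for the dilute Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

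\begin{abstract}
We consider the Ising model on $\Z^d$, $d\geq3$, with bounded i.i.d.\ non-negative couplings, which are allowed to vanish. We prove that the truncated two-point function of the plus state decays exponentially, almost surely and on average, at every temperature below the slab percolation threshold. This regime contains all $T<T_c/2$, whatever the law of the couplings, and is conjectured to be the whole ordered phase. In the same regime we deduce exponential mixing of the plus state, smoothness of the free energy and of the magnetisation, and uniqueness of the FK-Ising measure. For constant couplings, the argument is a short new proof of the theorem of Duminil-Copin, Goswami and Raoufi.
\end{abstract}

\section{Introduction}

The Ising model with random ferromagnetic couplings is the standard model of a magnet with impurities. It has an ordered phase exactly when the edges with positive coupling form a supercritical percolation \cite{CCF85,ACCN87}. A basic question is whether truncated correlations decay exponentially in this phase. For constant couplings, exponential decay above the critical temperature goes back to \cite{ABF87}. Below it, the question was answered much later by Duminil-Copin, Goswami and Raoufi \cite{DGR20}, who relied on Bodineau's slab theorem \cite{Bod05}. A second argument, based on sprinkling, is proposed in \cite{GPPS26}.

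Disorder brings new difficulties. A typical environment contains arbitrarily large atypical regions, and these produce Griffiths singularities \cite{Gri69}. Multi-scale expansions \cite{FI84} can accommodate them, but only in perturbative regimes. The main non-perturbative tool in the ordered phase is the coarse graining of Wouts \cite{Wou08}, which extends that of Pisztora \cite{Pis96} and leads to the Wulff construction \cite{Wou09}. It is valid under a hypothesis of slab percolation. Coarse graining shows that finite random cluster components are small. It does not bound the correlations between the events that two distant points lie in the infinite component, and these also contribute to the truncated two-point function. To our knowledge, no non-perturbative exponential bound on this function was known for random couplings.

We prove such a bound in the whole regime where the coarse graining is available. We first introduce some notation and define the model. Distances and diameters are measured in the sup-norm $|\cdot|$, and $x\sim y$ means that $x$ and $y$ are nearest neighbours. Set $\Lambda_n=[-n,n]^d\cap\Z^d$ and $\Lambda_n(x)=x+\Lambda_n$. For $\Lambda\subset\Z^d$, let $\overline E(\Lambda)$ be the set of edges with at least one endpoint in $\Lambda$, and let $\ext\Lambda$ be the set of their endpoints outside $\Lambda$.

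\paragraph{The dilute Ising model.} Under $\PP$, let $J=(J_e)$ be i.i.d.\ random variables in $[0,1]$ indexed by the edges of $\Z^d$. For $\beta\geq0$ and $\Lambda$ finite, the measure $\nu^+_\Lambda$ gives to a configuration $\sigma\in\{\pm1\}^{\Z^d}$ equal to $+1$ outside $\Lambda$ a probability proportional to
\[
\exp\Big(\beta\sum_{xy\in\overline E(\Lambda)}J_{xy}\sigma_x\sigma_y\Big).
\]
We write $Z^+_\Lambda$ for the partition function and $\nu^+$ for the limit as $\Lambda\uparrow\Z^d$. Expectations are denoted by $\langle\cdot\rangle^+_\Lambda$ and $\langle\cdot\rangle^+$, and $\langle f;g\rangle=\langle fg\rangle-\langle f\rangle\langle g\rangle$. All these objects depend on $J$ and $\beta$. The magnetisation, the free energy and the critical point are
\[
m(\beta)=\EE\langle\sigma_0\rangle^+,\qquad
f(\beta)=\lim_{N\to\infty}\frac{\EE\log Z^+_{\Lambda_N}}{|\Lambda_N|},\qquad
\beta_c=\inf\{\beta:m(\beta)>0\}.
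\]
We assume throughout that $\PP[J_e>0]>p_c$, where $p_c$ is the threshold of bond percolation on $\Z^d$. This is equivalent to $\beta_c<\infty$.

\paragraph{Slab percolation.} Let $\phi^\xi_\Lambda$ be the FK-Ising measure on $\overline E(\Lambda)$ with edge parameters $1-e^{-2\beta J_e}$ and boundary condition $\xi$ (see Section~\ref{sec:fk}). The free and wired conditions are denoted by $0$ and $1$. Set $S_{N,h}=\{1,\dots,N-1\}^{d-1}\times\{1,\dots,h-1\}$. As in \cite{Wou08}, we say that \emph{slab percolation} occurs if, for some $h\geq2$,
\begin{equation}\label{eq:SP}
\inf_{N}\ \inf_{x,y\in S_{N,h}\cup\,\ext S_{N,h}}\EE\,\phi^0_{S_{N,h}}[x\leftrightarrow y]>0.
\end{equation}
This property is monotone in $\beta$, and we let $\bs\geq\beta_c$ be its threshold. Our main result is the following.

\begin{Thm}[Exponential decay of truncated correlations]\label{thm:main}
Let $d\geq3$ and $\beta>\bs$. There exist $c,C>0$ and a random variable $R=R(J)$, with $\PP[R\geq r]\leq Ce^{-cr}$ for every $r\geq0$, such that
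\begin{equation}\label{eq:quenched}
\langle\sigma_0;\sigma_x\rangle^+\leq e^{-c|x|}\qquad\text{whenever }|x|\geq R.
\end{equation}
Moreover, for every $x\in\Z^d$,
\begin{equation}\label{eq:averaged}
\EE\langle\sigma_0;\sigma_x\rangle^+\leq Ce^{-c|x|}.
\end{equation}
The constants can be chosen uniformly for $\beta$ in compact subsets of $(\bs,\infty)$.
\end{Thm}

\begin{Rem}
Wouts \cite{Wou08} conjectures that $\bs=\beta_c$. We do not prove this, and so we say nothing about the possibly empty interval $(\beta_c,\bs]$. Two explicit bounds are available. By comparison with Bernoulli percolation, $\EE[1-e^{-2\beta J_e}]\geq p_c$ when $\beta>\beta_c$, and \eqref{eq:SP} holds when $\EE[\tanh(\beta J_e)]>p_c$; see \cite{ACCN87} and \cite[Section 2.2]{Wou08}. Since $\tanh(2t)\geq1-e^{-2t}$ for $t\geq0$, it follows that
\[
\beta_c\leq\bs\leq2\beta_c
\]
for every law of the couplings. If $J_e\in\{0,1\}$, the same bounds give $\bs-\beta_c\leq\frac12\log2$, whereas $\beta_c$ diverges as $\PP[J_e=1]$ decreases to $p_c$.
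\end{Rem}

\begin{Rem}
For constant couplings, $\bs=\beta_c$ by \cite{Bod05}, and we recover the exponential decay proved in \cite{DGR20}. In general, the GHS inequality extends \eqref{eq:quenched} and \eqref{eq:averaged}, with the same constants, to all finite volumes with plus boundary conditions and to all non-negative magnetic fields.
\end{Rem}

\paragraph{Consequences.} The next three statements follow from Theorem~\ref{thm:main} by classical arguments. In all of them $d\geq3$.

\begin{Coro}[Exponential mixing of the plus state]\label{cor:mixing}
For every $\beta>\bs$ there exist $c,C>0$ such that, for every $n\geq1$,
\[
\EE\sup_{A,B}\big|\nu^+[A\cap B]-\nu^+[A]\nu^+[B]\big|+\EE\sup_A\big|\nu^+_{\Lambda_{2n}}[A]-\nu^+[A]\big|\leq Ce^{-cn},
\]
where $A$ and $B$ range over the events depending on the spins in $\Lambda_n$ and in $\Z^d\setminus\Lambda_{2n}$ respectively.
\end{Coro}

\begin{Coro}[Smoothness]\label{cor:smooth}
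The functions $m$ and $f$ are infinitely differentiable on $(\bs,\infty)$.
\end{Coro}

Let $\phi^0$ and $\phi^1$ be the limits of $\phi^0_\Lambda$ and $\phi^1_\Lambda$ as $\Lambda\uparrow\Z^d$. By \cite[Theorem 2.3]{Wou08}, they coincide except for at most countably many values of $\beta$. For constant couplings there are no exceptional values \cite{Rao20}. We remove them above the slab threshold.

\begin{Coro}[Uniqueness of the FK-Ising measure]\label{cor:unique}
For every $\beta>\bs$, one has $\phi^0=\phi^1$ almost surely.
\end{Coro}

\noindent\textbf{Description of the proof.} By the switching lemma, $\langle\sigma_0;\sigma_x\rangle^+$ is at most the probability that a double random current with sources $0$ and $x$ does not connect $0$ to the boundary. In \cite{DGR20}, connectivity estimates for currents are obtained by collapsing large boxes to points, and the cost of this operation is controlled through the uniqueness of the FK-Ising measure. A multi-valued map then joins long paths to each other. With random couplings, uniqueness is one of the things to be proved. In addition, a long path can favour the regions where the environment makes it hard to join to anything.

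We use neither of these steps. We first reveal the component $K$ of $0$ and $x$ in the odd part of the sourced current. Outside $K$, both currents are sourceless. If we give the sign $+1$ to their boundary cluster and independent signs to the other clusters, we obtain a field $\tau$ distributed as the product of two independent Ising configurations. For two currents on the same graph this description of the XOR-Ising model is known \cite{Lis22,DLQ25}, and it extends at once to nested graphs.

The new step is to apply this description twice. Reversing $\tau$ outside the boundary cluster gives a second field $\tau'$ with the same law. Coarse graining shows that both fields have a positive average in most boxes, and a box where both averages are positive must meet the boundary cluster. A Peierls argument, uniform in $K$, then brings the boundary cluster close to $K$ at a number of places proportional to $|x|$.

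Finally, given their parities, the currents contain an independent sprinkling of even edges. Each close approach therefore offers a fresh chance to join $K$ to the boundary. This last step is a standard exploration; one of the same kind is used for currents in \cite[Section 6]{GPPS26}.

\section{Preliminaries}

In this section $J$ and $\beta$ are fixed, except where $\EE$ or $\PP$ appears. Given a finite set $V\subset\Z^d$, let $G=V^\fg$ be the multigraph with edge set $\overline E(V)$ in which all the vertices outside $V$ are identified with a single vertex $\fg$. For $K\subset V$, let $G\setminus K$ be the graph obtained by deleting the vertices of $K$ and the edges incident to them. If $H$ is a graph of this form, $\nu_H$ denotes the Ising measure on $H$ with couplings $\beta J_e$, conditioned on $\sigma_\fg=1$. In particular $\nu_G=\nu_V^+$.

\subsection{Correlation inequalities}

The GHS inequality \cite{GHS70} says that truncated two-point functions decrease when non-negative fields are increased. Together with the FKG inequality, it gives
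\begin{equation}\label{eq:GHS}
0\leq\langle\sigma_u;\sigma_v\rangle^+_\Lambda\leq\langle\sigma_u;\sigma_v\rangle^+\qquad\text{for every finite }\Lambda.
\end{equation}
We also use a bound of Lebowitz \cite{Leb72}. Let $F,F'$ take values in $[-1,1]$ and depend on the spins in finite sets $S,S'$ respectively. The functions $\sum_{u\in S}\sigma_u\pm F$ and $\sum_{v\in S'}\sigma_v\pm F'$ are increasing, so the FKG inequality and \eqref{eq:GHS} imply that
\begin{equation}\label{eq:Leb}
\big|\langle F;F'\rangle^+_\Lambda\big|\leq\sum_{u\in S}\sum_{v\in S'}\langle\sigma_u;\sigma_v\rangle^+ .
\end{equation}

\subsection{Random cluster model}\label{sec:fk}

Let $\xi$ be a percolation configuration on the edges outside $\overline E(\Lambda)$. The measure $\phi^\xi_\Lambda$ gives to $\omega\in\{0,1\}^{\overline E(\Lambda)}$ a probability proportional to
\[
2^{k^\xi(\omega)}\prod_{e\in\overline E(\Lambda)}(e^{2\beta J_e}-1)^{\omega_e},
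\]
where $k^\xi(\omega)$ counts the clusters of $\omega\cup\xi$ that meet $\Lambda\cup\ext\Lambda$. The measure $\phi_H$ on a finite graph $H$ is defined in the same way, by counting all clusters. We use the domain Markov property and the monotonicity in boundary conditions without comment; see \cite{Gri06}. We also use the Edwards--Sokal coupling: if $\omega\sim\phi_H$, and one gives the spin $+1$ to the cluster of $\fg$ and independent uniform spins to the other clusters, the result has law $\nu_H$.

For a box $B$, let $U(B,\ell)$ be the event that $\omega$, restricted to $\overline E(B)$, has a cluster touching all $2d$ faces of $\ext B$ and no other cluster of diameter at least $\ell$. We call this cluster the \emph{crossing cluster} of $B$.

\begin{Prop}[{\cite[Theorem 2.1]{Wou08}}]\label{prop:Wouts}
Assume \eqref{eq:SP}. There exist $c_0,\kappa>0$ such that, for every $N$ large enough and every $\ell\in[\kappa\log N,N]$, the box $B=\{1,\dots,N-1\}^d$ satisfies
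\[
\EE\inf_\xi\phi^\xi_B[U(B,\ell)]\geq1-e^{-c_0\ell}.
\]
\end{Prop}

For $\ell\geq h$, a translate of $S_{\ell+1,h}$ that contains $0$ and has $(\ell,0,\dots,0)$ on its exterior boundary fits inside $\Lambda_\ell$. Hence \eqref{eq:SP} also provides $\theta>0$ such that
\begin{equation}\label{eq:theta}
\EE\,\phi^0_{\Lambda_\ell}\big[0\text{ is connected to distance }\ell\big]\geq\theta\qquad\text{for every }\ell\geq h.
\end{equation}
The edges with $J_e>0$ form a supercritical Bernoulli percolation, to which the following result applies.

\begin{Prop}[{\cite{GM90,Pis96}, see also \cite[Section 7.4]{Gri99}}]\label{prop:Bernoulli}
With probability tending to $1$ as $L\to\infty$, the edges of $\Lambda_{3L}$ with $J_e>0$ form exactly one component of diameter at least $L$, and this component touches every face of $\Lambda_{3L}$.
\end{Prop}

\subsection{Switching lemma}

A \emph{current} $\n$ on $H$ assigns a non-negative integer to each edge. Its set of sources $\partial\n$ consists of the vertices at which the incident values have an odd sum, and its weight is $w(\n)=\prod_e(\beta J_e)^{\n_e}/\n_e!$. Set $Z_H^A=\sum_{\partial\n=A}w(\n)$. For a set $A$ of vertices other than $\fg$, the expectation of $\sigma_A=\prod_{v\in A}\sigma_v$ under $\nu_H$ is $Z^{A'}_H/Z^\emptyset_H$. Here $A'$ is whichever of $A$ and $A\cup\{\fg\}$ has even cardinality.

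Under $\bP^{A,B}_{H,G}$, let $\n_1$ and $\n_2$ be independent currents on $H$ and $G$, with sources $A$ and $B$ respectively, and with laws proportional to $w$. An edge is \emph{open} if $\n_1+\n_2$ is positive on it. An \emph{$H$-cluster} is a connected component of the graph formed by the vertices and the open edges of $H$. Let $\mathcal F^H_A$ be the event that each $H$-cluster contains an even number of vertices of $A$.

\begin{Lem}[Switching lemma \cite{GHS70,Aiz82,ADS15}]\label{lem:switch}
Let $H\subset G$, and let $A$ and $B$ be sets of vertices of $H$ and $G$ respectively. Then
\[
Z^A_HZ^B_G=\sum_{\partial\n_1=\emptyset,\ \partial\n_2=A\Delta B}w(\n_1)w(\n_2)\mathbf 1_{\mathcal F^H_A},
\]
where $\n_1$ ranges over currents on $H$ and $\n_2$ over currents on $G$.
\end{Lem}

\begin{proof}
Fix the sum $\m$ of the two currents, and view its restriction to $H$ as a multigraph. On the left, $\m$ contributes $w(\m)$ times the number of subgraphs of this multigraph whose set of odd vertices is $A$. This number vanishes unless $\mathcal F^H_A$ occurs. If it occurs, symmetric difference with one such subgraph shows that the number is unchanged when $A$ is replaced by $\emptyset$.
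\end{proof}

Taking $H=G$, $A=\{x,\fg\}$ and $B=\{0,\fg\}$, with $0$ and $x$ distinct vertices of $V$, gives the classical identity
\begin{equation}\label{eq:trunc}
\langle\sigma_0;\sigma_x\rangle^+_V=\langle\sigma_0\sigma_x\rangle^+_V\;\bP^{\{0,x\},\emptyset}_{G,G}[0\nleftrightarrow\fg],
\end{equation}
where the right-hand side is read as zero if $\langle\sigma_0\sigma_x\rangle_V^+=0$. We need one more consequence.

\begin{Lem}\label{lem:XOR}
Let $H=G\setminus K$ and $(\n_1,\n_2)\sim\bP^{\emptyset,\emptyset}_{H,G}$. Define $\tau\in\{\pm1\}^{V\setminus K}$ by giving the sign $+1$ to the $H$-cluster of $\fg$ and independent uniform signs to the other $H$-clusters. Then $\tau$ has the law of $(\sigma_v\sigma'_v)_{v\in V\setminus K}$, where $(\sigma,\sigma')\sim\nu_H\otimes\nu_G$.
\end{Lem}

\begin{proof}
For $A\subset V\setminus K$, the expectation of $\tau_A$ is the probability of $\mathcal F^H_{A'}$. By Lemma~\ref{lem:switch} this equals $Z^{A'}_HZ^{A'}_G/(Z^\emptyset_HZ^\emptyset_G)$, which is the expectation of $\sigma_A\sigma'_A$. These moments determine the law.
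\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We deduce the theorem from three propositions. The first is a coarse graining for the product of two Ising configurations. The second brings the boundary cluster of a sourceless double current close to any given long connected set. The third turns many close approaches into a connection.

Fix a scale $L\geq2$ and a set $T\subset\Lambda_{L-1}$ of \emph{test points}. Points of the renormalised lattice are called \emph{sites}. For a site $z\in\Z^d$, put
\[
B_z=\Lambda_{L-1}(Lz),\qquad D_z=\Lambda_{3L}(Lz),\qquad T_z=Lz+T.
\]
For $n\geq1$, we work in $V=\Lambda_{(n+1)L-1}$, with $G=V^\fg$. Given $K\subset V$, set
\[
H=G\setminus K,\qquad \bK=\{z\in\Z^d:\Lambda_L(Lz)\cap K\neq\emptyset\}\subset\Lambda_{n+1}.
\]
Let $\tau\in\{\pm1\}^{V\setminus K}$. A site $z\notin\bK$ is \emph{positive} for $\tau$ if $z\notin\Lambda_n$ or $\sum_{v\in T_z}\tau_v>0$. A site $z\notin\bK$ is a \emph{defect} of $\tau$ if it is not positive but has a positive nearest neighbour. Sites of $\bK$ are neither positive nor defects.

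The first proposition says that defects are rare wherever the environment is typical. It is proved in Section~\ref{sec:cg}.

\begin{Prop}\label{prop:cg}
Let $\beta>\bs$ and $\delta\in(0,1)$. One can choose $L$, $T$, a constant $a>0$, and a notion of \emph{regular} site, so that the following hold.
\begin{enumerate}
\item[(i)] Whether $z$ is regular depends only on the couplings in $D_z$, and $\PP[z\text{ is not regular}]\leq\delta$.
\item[(ii)] If $z$ is regular, the edges of $D_z$ with $J_e>0$ form exactly one component $\cG_z$ of diameter at least $L$. It touches every face of $D_z$, and $J_e\geq a$ on all its edges.
\item[(iii)] For every $J$, $n$ and $K$, and every finite set $Z$ of regular sites at mutual distances at least $7$,
\[
\nu_H\otimes\nu_G\big[\text{every site of $Z$ is a defect of }\sigma\sigma'\big]\leq\delta^{|Z|}.
\]
\end{enumerate}
The same $L$, $T$ and $a$ can be used at all inverse temperatures in a neighbourhood of $\beta$.
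\end{Prop}

A set of sites is \emph{$*$-connected} if it is connected when sites at sup-distance $1$ are declared adjacent. Let $\mathcal A_k$ be the family of $*$-connected subsets of $\Lambda_k$ of cardinality $k$. There is $\mu=\mu(d)\geq1$ such that $|\mathcal A_k|\leq\mu^k$ for all $k\geq1$. From now on we apply Proposition~\ref{prop:cg} with $\delta=\delta(d)$ chosen so that
\begin{equation}\label{eq:delta}
2\mu\,\delta^{1/(4\cdot7^d)}\leq\tfrac12 .
\end{equation}
Let $R_0=R_0(J)$ be the supremum of those $k$ for which some set in $\mathcal A_k$ contains at least $k/4$ irregular sites, with $\sup\emptyset=0$.

For $K,C\subset\Z^d$, let $Y(K,C)$ be the number of regular sites $z$ such that $\cG_z$ meets both $K$ and $C$. Given a pair of currents, let $\cC_H\subset\Z^d$ consist of $\Z^d\setminus V$ and of the vertices of $V$ in the $H$-cluster of $\fg$. The next proposition is the heart of the argument, and is proved in Section~\ref{sec:contacts}.

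\begin{Prop}\label{prop:contacts}
One has $\PP[R_0\geq k]\leq2^{1-k}$ for every $k\geq1$. Furthermore, let $|x|>L\max(R_0,6)$, and let $K\subset V$ contain $0$ and $x$ and be connected through edges with $J_e>0$. Then
\[
\bP^{\emptyset,\emptyset}_{H,G}\Big[Y(K,\cC_H)<\frac{|x|}{4L}\Big]\leq2^{2-|x|/L}.
\]
\end{Prop}

For a pair of currents on $G$, let $\cK$ be the connected component of $0$ in the graph of the edges on which $\n_1$ is odd. Set
\[
\varepsilon=\tanh(\beta a)^{2d(6L+1)^d}.
\]
The last proposition is proved in Section~\ref{sec:sprinkling}.

\begin{Prop}\label{prop:sprinkling}
Let $x\in V\setminus\{0\}$ satisfy $\langle\sigma_0\sigma_x\rangle_V^+>0$. For every $t>0$,
\[
\bP^{\{0,x\},\emptyset}_{G,G}\big[0\nleftrightarrow\fg,\ Y(\cK,\cC_G)\geq t\big]\leq7^d(1-\varepsilon)^{t/7^d}.
\]
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $J$ and $x$ with $|x|>L\max(R_0,6)$, and take $n$ so large that $x\in V$. We may assume that $\langle\sigma_0\sigma_x\rangle^+_V>0$, and we work under $\bP^{\{0,x\},\emptyset}_{G,G}$. The odd edges of $\n_1$ form a graph whose only vertices of odd degree are $0$ and $x$, so $x\in\cK$. Odd edges have positive couplings. If $0\nleftrightarrow\fg$, then $\cK\subset V$.

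Let $K\subset V$ be a possible value of $\cK$, and put $H=G\setminus K$. The event $\{\cK=K\}$ depends only on the values of $\n_1$ on the edges incident to $K$, and it forces $\n_1$ to be even on the edges between $K$ and $H$. On this event, the source constraint on the remaining edges says exactly that the restriction of $\n_1$ to $H$ is sourceless. Since the weights factorise, the pair $(\n_1|_H,\n_2)$ has conditional law $\bP^{\emptyset,\emptyset}_{H,G}$. As $\cC_H\subset\cC_G$, Proposition~\ref{prop:contacts} and a sum over $K$ give
\[
\bP^{\{0,x\},\emptyset}_{G,G}\Big[0\nleftrightarrow\fg,\ Y(\cK,\cC_G)<\frac{|x|}{4L}\Big]\leq2^{2-|x|/L}.
\]
Combining this with Proposition~\ref{prop:sprinkling} and \eqref{eq:trunc}, we obtain
\[
\langle\sigma_0;\sigma_x\rangle^+_V\leq2^{2-|x|/L}+7^d(1-\varepsilon)^{|x|/(4\cdot7^dL)}.
\]
The bound does not depend on $n$, so it holds for $\langle\sigma_0;\sigma_x\rangle^+$. This proves \eqref{eq:quenched} with $R=LR_0+C_1$, for a small enough $c$ and a large enough constant $C_1$. The tail of $R$ is given by Proposition~\ref{prop:contacts}. Since $\langle\sigma_0;\sigma_x\rangle^+\leq1$, the bound \eqref{eq:averaged} follows. The constants depend only on $d$, $L$ and a lower bound on $\varepsilon$. They are therefore locally uniform in $\beta$, by the last assertion of Proposition~\ref{prop:cg}.
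\end{proof}

\section{Proof of the coarse graining}\label{sec:cg}

\begin{proof}[Proof of Proposition~\ref{prop:cg}]
Let $\theta$ be as in \eqref{eq:theta}, and set
\[
\eta=\frac{\delta}{4d+2},\qquad\ell=\lfloor\sqrt L\rfloor,\qquad T=3\ell\Z^d\cap\Lambda_{L/2},\qquad M=|T|.
\]
Note that $M\to\infty$ as $L\to\infty$. We take $L$ large enough that $\ell\geq h$ and that $\Lambda_\ell(v)\subset B_0$ for every $v\in T$.

$\bullet$ \textbf{Step 1: regular sites.} For a pair $(\omega,\omega')$ of percolation configurations, let $W_z$ be the event that both satisfy $U(B_z,\ell)$ and that at least $\theta^2M/2$ points of $T_z$ belong to both crossing clusters. Put
\[
q_z=\max_{\xi,\xi'}\ \phi^\xi_{B_z}\otimes\phi^{\xi'}_{B_z}[W_z^c].
\]
We claim that $\EE q_0\to0$ as $L\to\infty$.

For $v\in T$, let $A_v$ be the event that $v$ is connected to distance $\ell$ inside $\Lambda_\ell(v)$, and let $\pi_v=\phi^0_{\Lambda_\ell(v)}[A_v]$. The edge sets $\overline E(\Lambda_\ell(v))$ are disjoint. Hence, for all $\xi$ and $\xi'$, the number of $v\in T$ such that both $\omega$ and $\omega'$ satisfy $A_v$ stochastically dominates a sum of independent Bernoulli variables of parameters $\pi_v^2$. The $\pi_v$ are i.i.d.\ under $\PP$. After averaging over $J$, this sum is therefore binomial, with parameters $M$ and $\EE\pi_0^2\geq\theta^2$. On $U(B_0,\ell)$, the event $A_v$ places $v$ in the crossing cluster. Proposition~\ref{prop:Wouts}, with $N=2L$, and Hoeffding's inequality now give
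\[
\EE q_0\leq2e^{-c_0\ell}+e^{-\theta^4M/2},
\]
which proves the claim.

Fix $L$ so large that $\EE q_0<\eta^2$, that $e^{-\theta^4M/8}\leq\eta$, and that the event in Proposition~\ref{prop:Bernoulli} has probability at least $1-\delta/4$. Then fix $a>0$ so small that, with probability at least $1-\delta/4$, no edge of $D_0$ has a coupling in $(0,a)$. Call $z$ \emph{regular} if it has the properties listed in (ii) and if $q_w\leq\eta$ for $w=z$ and for every $w\sim z$. By Markov's inequality, $z$ is irregular with probability at most $\delta/2+(2d+1)\eta=\delta$. This proves (i) and (ii).

There are only finitely many inequivalent boundary conditions, so $\EE q_0$ is continuous in $\beta$ when $L$ and $\theta$ are fixed. The inequality $\EE q_0<\eta^2$ thus persists in a neighbourhood of $\beta$. It is the only information on $\beta$ used below, which gives the last assertion of the proposition.

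$\bullet$ \textbf{Step 2: defects.} Couple $(\sigma,\sigma')\sim\nu_H\otimes\nu_G$ with $(\omega,\omega')\sim\phi_H\otimes\phi_G$ through two independent Edwards--Sokal couplings. If $w\in\Lambda_n\setminus\bK$, then all the edges of $\overline E(B_w)$ belong to $H$. On $W_w$, let $s_w$ be the product of the value of $\sigma$ on the crossing cluster of $\omega$ and the value of $\sigma'$ on the crossing cluster of $\omega'$. We say that $w\in\Lambda_n\setminus\bK$ is \emph{fine} if $W_w$ occurs and
\begin{equation}\label{eq:fine}
s_w\sum_{v\in T_w}\sigma_v\sigma'_v>0 .
\end{equation}
A fine site is positive for $\sigma\sigma'$ exactly when $s_w=1$.

If $|w|=n$, one face of $\ext B_w$ lies outside $V$. Both crossing clusters are then connected to $\fg$, so a fine site with $|w|=n$ is positive.

Next, two fine nearest neighbours $w$ and $w'$ satisfy $s_w=s_{w'}$. Indeed, the crossing cluster of $B_w$ contains a path that crosses $B_w$ in the direction $w'-w$. Consider the part of this path after its last visit to the hyperplane through $Lw$ orthogonal to $w'-w$. It has diameter at least $L$ and uses only edges of $\overline E(B_{w'})$, so it lies in the crossing cluster of $B_{w'}$. This applies to both $\omega$ and $\omega'$.

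These two observations show that, if $z$ is a defect, then $z$ or one of its nearest neighbours lies in $\Lambda_n\setminus\bK$ and is not fine.

$\bullet$ \textbf{Step 3: the estimate.} Let $Z'\subset\Lambda_n\setminus\bK$ be a set of sites at mutual distances at least $5$, with $q_w\leq\eta$ for all $w\in Z'$. Condition on $(\omega,\omega')$, and consider the sites $w\in Z'$ for which $W_w$ occurs. If $v\in T_w$ lies in both crossing clusters, then $s_w\sigma_v\sigma'_v=1$. Otherwise, in one of the two configurations, the cluster of $v$ has diameter less than $\ell$ and lies inside $B_w$. This cluster does not contain $\fg$ or any other test point of the boxes under consideration, and it is disjoint from their crossing clusters in that configuration. Its uniform spin therefore enters the product $s_w\sigma_v\sigma'_v$ and none of the other such products.

It follows that the products not attached to points of both crossing clusters are conditionally independent uniform signs. By Hoeffding's inequality, the conditions \eqref{eq:fine} fail independently, each with conditional probability at most $e^{-\theta^4M/8}\leq\eta$. Using the domain Markov property in each box in turn, we get
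\[
\mathrm{Prob}[\text{no site of $Z'$ is fine}]\leq\phi_H\otimes\phi_G\Big[\prod_{w\in Z'}(\eta+\mathbf 1_{W_w^c})\Big]\leq(2\eta)^{|Z'|}.
\]
If every site of $Z$ is a defect, Step 2 provides such a set $Z'$, of cardinality $|Z|$, with no fine site. There are at most $(2d+1)^{|Z|}$ possibilities for $Z'$. Since $2\eta(2d+1)=\delta$, this proves (iii).
\end{proof}

\section{Proof of the contact estimate}\label{sec:contacts}

We use the following fact from \cite[Lemma 2.1]{DP96}; see also \cite{Tim13}. Let $\mathcal U\subset\Z^d$ be finite, and suppose that both $\mathcal U$ and its complement are connected. Then the set of sites of $\mathcal U$ that have a nearest neighbour outside $\mathcal U$ is $*$-connected.

\begin{proof}[Proof of Proposition~\ref{prop:contacts}]
$\bullet$ \textbf{Step 1: Peierls bounds.} Suppose that a set $\Gamma\in\mathcal A_k$ contains at least $k/4$ sites with a given property. It then contains a set $Z$ of at least $k/(4\cdot7^d)$ such sites that are all congruent modulo $7$. There are at most $(2\mu)^k$ pairs $(\Gamma,Z)$, and the boxes $D_z$, $z\in Z$, are disjoint. By Proposition~\ref{prop:cg}(i) and \eqref{eq:delta}, the probability that some set in $\mathcal A_k$ contains at least $k/4$ irregular sites is at most $2^{-k}$. Summing over $k$ gives the tail bound on $R_0$.

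Now fix $J$, $x$ and $K$ as in the statement. Sample $(\n_1,\n_2)\sim\bP^{\emptyset,\emptyset}_{H,G}$, define $\tau$ as in Lemma~\ref{lem:XOR}, and set
\begin{equation}\label{eq:flip}
\tau'_v=\begin{cases}\tau_v&\text{if }v\in\cC_H,\\-\tau_v&\text{otherwise.}\end{cases}
\end{equation}
Given the currents, $\tau$ and $\tau'$ have the same law. By Lemma~\ref{lem:XOR}, each of them is therefore distributed as $\sigma\sigma'$. Let $\mathcal E$ be the event that, for some $k\geq|x|/L$, some set in $\mathcal A_k$ contains at least $k/4$ regular defects of $\tau$, or at least $k/4$ regular defects of $\tau'$. The same count as above, now with Proposition~\ref{prop:cg}(iii), shows that $\mathcal E$ has probability at most
\[
2\sum_{k\geq|x|/L}2^{-k}\leq2^{2-|x|/L}.
\]
It remains to prove that $Y(K,\cC_H)\geq|x|/(4L)$ outside $\mathcal E$.

$\bullet$ \textbf{Step 2: a surface around $K$.} All the sites outside $\Lambda_{n+1}$ are positive for both $\tau$ and $\tau'$. Let $\mathcal R$ be the connected component, in the set of sites positive for both, that contains them. The set $\bK$ is connected because $K$ is, and it is disjoint from $\mathcal R$. Let $\mathcal U$ be the component of $\Z^d\setminus\mathcal R$ that contains $\bK$. It is finite. Its complement is connected, since $\mathcal R$ is connected and every other component of $\Z^d\setminus\mathcal R$ is adjacent to $\mathcal R$. Hence
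\[
\Gamma=\{z\in\mathcal U:z\sim z'\text{ for some }z'\in\mathcal R\}
\]
is $*$-connected. Let $k=|\Gamma|$.

The sets $\Gamma$ and $\mathcal U$ have the same bounding box. This box contains $0$ and a site of norm at least $|x|/L-1$, and its diameter is at most $k-1$. Therefore $\Gamma\in\mathcal A_k$ and $k\geq|x|/L>R_0$. In particular, $\Gamma$ contains fewer than $k/4$ irregular sites.

A site of $\Gamma\setminus\bK$ has a neighbour in $\mathcal R$ but is not in $\mathcal R$, so it is a defect of $\tau$ or of $\tau'$. Outside $\mathcal E$, fewer than $k/2$ regular sites of $\Gamma$ are of this kind. Thus $\Gamma\cap\bK$ contains at least $k/4\geq|x|/(4L)$ regular sites.

$\bullet$ \textbf{Step 3: each of these sites is counted by $Y$.} Let $z\in\Gamma\cap\bK$ be regular. The set $K$ meets $\Lambda_L(Lz)$ and has diameter larger than $6L$. It therefore contains a path of edges with positive couplings from $\Lambda_L(Lz)$ to the boundary of $D_z$. By Proposition~\ref{prop:cg}(ii), this path lies in $\cG_z$. So $\cG_z$ meets $K$.

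If $D_z\not\subset V$, an entire face of $D_z$ lies in $\Z^d\setminus V\subset\cC_H$, and $\cG_z$ touches this face. Suppose instead that $D_z\subset V$, and choose $z'\in\mathcal R$ with $z'\sim z$. Then $z'\in\Lambda_n$, so that
\[
\sum_{v\in T_{z'}}\tau_v>0\qquad\text{and}\qquad\sum_{v\in T_{z'}}\tau'_v>0 .
\]
By \eqref{eq:flip}, this is impossible unless some point of $T_{z'}$ lies in $\cC_H$. Such a point belongs to $\Lambda_{2L}(Lz)$ and is joined to $\fg$ by an open path in $H$. Open edges have positive couplings. The path, stopped when it reaches the boundary of $D_z$, has diameter at least $L$ and hence lies in $\cG_z$. In both cases $\cG_z$ meets $\cC_H$, which completes the proof.
\end{proof}

\section{Proof of connection via sprinkling}\label{sec:sprinkling}

\begin{proof}[Proof of Proposition~\ref{prop:sprinkling}]
Condition on the parities of $\n_1$ and $\n_2$ on all edges. These determine $\cK$, and we may assume that $\fg\notin\cK$. The source constraints involve only the parities, so the values of the currents are conditionally independent. An edge on which one of the currents is odd is open. Any other edge $e$ is open with probability
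\[
1-\cosh(\beta J_e)^{-2}=\tanh(\beta J_e)^2.
\]
Declare the edges of $\Z^d$ outside $\overline E(V)$ to be open. We obtain an independent percolation on $\Z^d$ in which $\cC_G$ is the cluster of $\Z^d\setminus V$. For each regular $z$, all the edges of $\cG_z$ are open with probability at least $\varepsilon$.

Fix a residue class modulo $7$, and let $Z$ be the finite set of regular sites in this class for which $\cG_z$ meets $\cK$. The graphs $\cG_z$, $z\in Z$, are vertex-disjoint. First reveal all the edges that belong to none of them. Then repeat the following step for as long as possible: choose an unrevealed $\cG_z$, $z\in Z$, that has a vertex joined to $\Z^d\setminus V$ by revealed open edges, and reveal all its edges.

When the procedure stops, every $\cG_z$ with $z\in Z$ that meets $\cC_G$ has been revealed. Otherwise, follow an open path from $\Z^d\setminus V$ to an unrevealed one. The first unrevealed graph that the path meets could still be chosen.

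At each step, the chosen graph is entirely open with conditional probability at least $\varepsilon$. When this happens, $\cK$, and hence $0$, is connected to $\fg$. Consequently, the probability that $0\nleftrightarrow\fg$ and that $\cC_G$ meets at least $s$ of the graphs $\cG_z$, $z\in Z$, is at most $(1-\varepsilon)^s$. If $Y(\cK,\cC_G)\geq t$, one of the $7^d$ residue classes contributes at least $t/7^d$. A union bound concludes the proof.
\end{proof}

\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:mixing}]
Letting $\Lambda\uparrow\Z^d$ in \eqref{eq:Leb} and approximating $B$ by cylinder events, we see that the first supremum is at most
\[
\Sigma_n=\sum_{u\in\Lambda_n}\sum_{v\notin\Lambda_{2n}}\langle\sigma_u;\sigma_v\rangle^+ .
\]
By \eqref{eq:averaged} and translation invariance, $\EE\Sigma_n$ is exponentially small in $n$.

Since $\nu^+_{\Lambda_{2n}}$ stochastically dominates $\nu^+$, the second supremum is at most
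\[
\sum_{u\in\Lambda_n}\big(\langle\sigma_u\rangle^+_{\Lambda_{2n}}-\langle\sigma_u\rangle^+\big).
\]
Start from $\nu^+_{\Lambda_N}$, with $N>2n$, and condition the spins of $\ext\Lambda_{2n}$ to be $+1$, one after the other. Each intermediate measure is of the form $\nu^+_\Lambda$. Conditioning on $\sigma_v=1$ increases the expectation of $\sigma_u$ by
\[
\frac{\langle\sigma_u;\sigma_v\rangle^+_\Lambda}{1+\langle\sigma_v\rangle^+_\Lambda}\leq\langle\sigma_u;\sigma_v\rangle^+,
\]
where we used \eqref{eq:GHS}. Summing over $u$ and $v$ and letting $N\to\infty$, we find that the second supremum is also at most $\Sigma_n$.
\end{proof}

For an edge $e=xy$, write $\sigma_e=\sigma_x\sigma_y$. Let $\langle\cdot\rangle^0$ be the infinite-volume free state, and set $u^\#(\beta)=\EE[J_e\langle\sigma_e\rangle^\#]$ for $\#\in\{0,+\}$. These functions do not depend on $e$, and they are non-decreasing by Griffiths' inequalities. The free energy does not depend on the boundary condition. Differentiating in finite volume and using monotonicity in the volume therefore gives
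\begin{equation}\label{eq:energy}
f(\beta)-f(0)=d\int_0^\beta u^+(s)\,\mathrm ds=d\int_0^\beta u^0(s)\,\mathrm ds .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
By \eqref{eq:energy}, it suffices to prove that $m$ and $u^+$ are smooth. Let $X$ be either $\sigma_0$ or $J_e\sigma_e$, with $e$ incident to $0$, and put $F_N(\beta)=\EE\langle X\rangle^+_{\Lambda_N}$. The $k$-th derivative of $F_N$ is the sum, over $e_1,\dots,e_k\in\overline E(\Lambda_N)$, of the averaged joint cumulants of $X,J_{e_1}\sigma_{e_1},\dots,J_{e_k}\sigma_{e_k}$ under $\nu^+_{\Lambda_N}$.

Let $r$ be the largest distance from the origin to one of the $e_i$. When $r$ is large, the $k+1$ variables can be split into two non-empty groups whose supports are at distance at least $r/k-2$. Write the cumulant as a polynomial in the moments. If each moment is replaced by the product of its parts in the two groups, the polynomial vanishes. By \eqref{eq:Leb} and \eqref{eq:averaged}, the error made in this replacement has expectation at most $C_ke^{-cr/k}$.

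The number of $k$-tuples with a given $r$ is polynomial in $r$. Each derivative of $F_N$ is thus bounded uniformly in $N$ on compact subsets of $(\bs,\infty)$. By the Arzel\`a--Ascoli theorem, the pointwise limit of $F_N$ is infinitely differentiable there.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unique}]
By \eqref{eq:energy}, $u^0=u^+$ almost everywhere. On $(\bs,\infty)$, the function $u^+$ is continuous by the previous proof and $u^0$ is monotone, so the two agree at every point of this interval. As $\langle\sigma_e\rangle^0\leq\langle\sigma_e\rangle^+$, these expectations are almost surely equal on every edge with $J_e>0$. By the Edwards--Sokal coupling, the probability that $e$ is open is
\[
\tfrac12\big(1-e^{-2\beta J_e}\big)\big(1+\langle\sigma_e\rangle^\#\big),
\]
with $\#=0$ for $\phi^0$ and $\#=+$ for $\phi^1$. The two measures are stochastically ordered and have the same edge marginals, so they are equal.
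\end{proof}

\end{document}
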